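# Differential equations with a non-solvable Lie algebra cannot be solved by definite integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solvers for non-linear constraints accept functions defined by differential equations. We ask when such a definition can be replaced by a finite formula in the coefficients, built from definite and contour integrals, other linear operators, composition, implicit functions and arbitrary analytic or smooth functions. For analytic systems $x'=f_0(x)+\sum_i a_i(t)f_i(x)$ we prove that this is possible exactly when the Lie algebra of the $f_i$ is solvable on the orbit of the initial point. Indefinite integrals then suffice. In particular, no such formula solves the general Riccati equation or $y''=a(t)y$. The proof is unconditional and rests on a lower bound for constant-depth arithmetic formulas.

## 1 Introduction

A $\delta$-complete decision procedure [9] needs only approximations of the functions in its input. For this reason the `ksmt` calculus of Brauße, Korovin, Korovina and Müller [5] admits functions given implicitly by ordinary differential equations (ODEs). There are also procedures designed for ODEs [10] and for nested integrals [21]. This raises a basic question of computable analysis: is solving an ODE a stronger operation than integration?

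Complexity theory gives only a conditional answer. Integration of polynomial-time functions corresponds to $\#\mathsf P$ [8], while Lipschitz ODEs can be $\mathsf{PSPACE}$-complete [12]. For analytic data both operations preserve polynomial time [17, 18], so this distinction disappears.

The classical answer is also incomplete. Liouville [15] showed that Riccati equations need not be solvable by quadratures, and differential and topological Galois theory extend his result [13]. These theories concern *indefinite* integrals. Their obstructions fail for definite integrals with parameters. For example, Bessel's equation of order zero is not solvable in Liouville's sense, yet it has the solution $\int_0^\pi\cos(t\sin s)\,ds$. They therefore leave open whether some nested integral of Euler, Laplace or Cauchy type solves $y''=a(t)y$ for all $a$. We know of no earlier theorem that excludes such a formula.

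We settle the question for all analytic systems
$$x'=f_0(x)+\sum_{i=1}^m a_i(t)f_i(x),\qquad x(0)=x_0,\tag{1.1}$$
with arbitrary coefficient functions $a_i$. The Lie algebra generated by $f_0,\dots,f_m$ may have infinite dimension. We prove three statements.

1. The map $a\mapsto x(1)$ is locally given by a finite formula, in the wide sense of Section 3, **if and only if the Lie algebra is solvable at $x_0$**. In that case indefinite integrals suffice (Theorem 2).
2. There is no such formula for the general Riccati equation, for $y''=a(t)y$, or for $x''=V(x)+a(t)$ with $V$ not affine (Corollary 1).
3. In the non-solvable case, ODE constraints cannot be eliminated by using integrals, auxiliary variables and inequalities. For generic $a$, no constraint system of this kind determines $x(1)$ (Theorem 3).

The proof compares derivatives of high order with respect to $a$. We show that those of a finite formula are approximated by small arithmetic formulas of bounded depth. Those of a non-solvable ODE encode iterated matrix multiplication, by the commutator technique of Barrington [3] and Ben-Or and Cleve [4]. The lower bound of Limaye, Srinivasan and Tavenas [14] then gives a contradiction. These combinatorial ingredients are known, and we prove the versions we need. Our contribution is their transfer to operators on function spaces and the resulting criterion. The closest argument in spirit that we know concerns discrete sequence models [16] and assumes $\mathsf{TC}^0\ne\mathsf{NC}^1$.

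Section 3 defines formulas and treats the solvable case. Section 4 contains the combinatorial ingredients. Section 5 proves the criterion, Section 6 applies it to constraints, and Section 7 concludes.

## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$. A *box* is a finite product of non-degenerate compact intervals. The empty product is a point, and functions on it are numbers. Complex-valued functions are treated as pairs of real-valued ones. For a smooth function $u$ on a box $K$, put
$$\|u\|_p=\max_{|\alpha|\le p}\sup_K|\partial^\alpha u|,\qquad |u|_\rho=\sup_\alpha\frac{\rho^{|\alpha|}}{\alpha!}\sup_K|\partial^\alpha u|.$$
Then $u$ is analytic on $K$ exactly when $|u|_\rho<\infty$ for some $\rho>0$.

Coefficients are taken from the Fréchet space $\mathcal O$ of entire functions that are real on $\mathbb R$. Restricting to such coefficients only strengthens the negative results.

### Basic notions of geometric control

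Let $f_0,\dots,f_m$ be analytic vector fields on an open subset of $\mathbb R^n$ containing $x_0$. Let $\mathcal U\subseteq\mathcal O^m$ be the open set of those $a$ for which the solution of (1.1) exists on $[0,1]$. The *endpoint map* is $E(a)=x(1)$.

We regard vector fields as first-order differential operators. Let $\mathfrak g$ be the real Lie algebra generated by $f_0,\dots,f_m$. Its derived series is $\mathfrak g^{(0)}=\mathfrak g$, $\mathfrak g^{(r+1)}=[\mathfrak g^{(r)},\mathfrak g^{(r)}]$. For a subspace $\mathfrak a\subseteq\mathfrak g$ put $\mathfrak a(x)=\{X(x):X\in\mathfrak a\}$.

**Definition 1.** System (1.1) is *solvable at $x_0$* if $\mathfrak g^{(r)}(x_0)=0$ for some $r$.

The *orbit* of a point consists of the points reached from it by concatenating flows of fields in $\mathfrak g$. We use the Nagano–Sussmann theorem [1, Chapter 5]: each orbit of a Lie algebra $\mathfrak g$ of analytic vector fields is a connected immersed analytic submanifold with tangent spaces $\mathfrak g(x)$. By local existence within orbits and uniqueness, every solution of (1.1) is a curve in the orbit of $x_0$.

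**Lemma 1.** *If $\mathfrak a$ is an ideal of $\mathfrak g$, then $\dim\mathfrak a(x)$ is constant on each orbit.*

*Proof.* Let $\Theta_t$ be the flow of $f\in\mathfrak g$, and let $X\in\mathfrak a$. The analytic curve $t\mapsto(\Theta_t^*X)(x)$ has derivatives $(\mathrm{ad}_f^{\,l}X)(x)\in\mathfrak a(x)$ at $0$, so it stays in $\mathfrak a(x)$. Hence $\dim\mathfrak a(\Theta_tx)\le\dim\mathfrak a(x)$. Reversing time gives equality. ∎

## 3 The quadrature calculus

Informally, a formula is a finite computation on functions. It reads $a$, applies linear operators and pointwise non-linear operations in any number of variables, and returns numbers. There are two versions, *analytic* and *smooth*, according to the regularity of the functions involved.

**Definition 2.** A linear operator $\Lambda$ from functions on one box to functions on another is *admissible* under the following condition.

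- Analytic case: for every $\rho>0$ there are $\rho',C>0$ with $|\Lambda u|_{\rho'}\le C|u|_\rho$.
- Smooth case: there is an integer $\theta\ge1$ such that for every $p$ there is $C$ with $\|\Lambda u\|_p\le C\|u\|_{\theta p+\theta}$.

Both cases include evaluation, adding a dummy variable, differentiation, indefinite integration, and integration of some variables against any finite measure. The smooth case includes all operators that lose a bounded number of derivatives, such as pseudodifferential operators localised by cut-off functions.

**Rules.** A *formula* is a finite list of functions on fixed boxes, depending on $a$. Each is obtained by one of the following rules, where $v,v_l$ denote earlier functions.

- **(I) Input.** Take $a_i$ on a real interval. In the analytic case one may also take $\operatorname{Re}a_i$ or $\operatorname{Im}a_i$ on a rectangle in $\mathbb C$.
- **(L) Linear operator.** Take $\Lambda v$ for a fixed admissible $\Lambda$.
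- **(S) Superposition.** Take $x\mapsto\Phi(x,v_1(x),\dots,v_p(x))$, where $p\ge0$ and $\Phi$ is any fixed analytic (respectively smooth) function on an open set containing the arguments.
- **(C) Composition.** Take $x\mapsto v(v_1(x),\dots,v_p(x))$, where the arguments lie in the box of $v$.
- **(R) Regular root.** Given $v_1,\dots,v_p$ on $K\times K'$ with $\dim K'=p$, take a component of a continuous solution $g:K\to\operatorname{int}K'$ of $v_l(x,g(x))=0$, $l\in[p]$. The Jacobian in the $K'$-variables must be invertible along the solution.

**Definition 3.** Fix $a^0\in\mathcal U$ and a formula defined at $a^0$, with a choice of the roots in (R). The formula *represents $E$ near $a^0$* if the following holds for all $k$, all $b_1,\dots,b_k\in\mathcal O^m$ and all sufficiently small $\varepsilon\in\mathbb R^k$. At
$$a=a^0+\varepsilon_1b_1+\dots+\varepsilon_kb_k\tag{3.1}$$
the formula is defined, with roots chosen by continuity, and its last $n$ entries are the components of $E(a)$.

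A formula is *classical* if it uses only real inputs, analytic superpositions, indefinite integrals in one variable, evaluation at a point, and the passage from a number to a constant function.

For example, let $H$ be any analytic kernel. Wherever its denominator does not vanish, the expression
$$\int_0^1\exp\left(\oint_{|\zeta|=1}\frac{d\zeta}{1+\int_0^1H(s,t,\zeta)\,a\big(t+\zeta a'(s)\big)\,dt}\right)ds$$
is an analytic formula.

*Remark 1.* Some regularity assumption is necessary. Consider
$$y_\pm'=y_\mp-y_\pm\pm a(t)y_\pm,\qquad (y_+,y_-)(0)=(1,0).$$
Its Lie algebra contains $\mathfrak{sl}_2$. Let $\chi(t)$ be the random telegraph signal [11] that starts at $+1$ and changes sign at rate one. By the Feynman–Kac formula, $y_\pm(1)$ is the expectation of $\mathbf 1_{\chi(1)=\pm1}\exp\int_0^1\chi a$. Taking $[0,1]$ as the probability space gives
$$y_\pm(1)=\int_0^1w_\pm(s)\exp\Big(\int_0^1H(s,t)a(t)\,dt\Big)ds$$
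with bounded *measurable* $w_\pm$ and $H$. Theorem 2 shows that no smooth formula gives the same values.

### 3.1 A sufficient condition

For finite-dimensional Lie algebras, results of the following kind go back to Lie; see also [23, 6]. We give a proof that does not assume finite dimension.

**Theorem 1.** *If (1.1) is solvable at $x_0$, then near every $a^0\in\mathcal U$ a classical formula represents $E$.*

*Proof.* Restrict all fields to the orbit $O$ of $x_0$. By Lemma 1, $\mathfrak g$ is now solvable. It is also transitive, meaning that $\mathfrak g(x)=T_xO$ everywhere.

We claim that for any solvable transitive algebra, every point has a neighbourhood in which solutions are given by a classical formula in $a$ and the initial value. We use induction on $\dim O$, the case of dimension zero being trivial.

Let $\mathfrak a$ be the last non-zero term of the derived series. It is an abelian ideal, and by Lemma 1 the number $p=\dim\mathfrak a(x)\ge1$ is constant. Choose $p$ fields of $\mathfrak a$ that are independent at the given point. They commute, so they equal $\partial_{z_1},\dots,\partial_{z_p}$ in some analytic coordinates $(y,z)$ centred there.

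For $f\in\mathfrak g$, the field $[\partial_{z_l},f]$ lies in $\mathfrak a$. It therefore has no $y$-component and commutes with every $\partial_{z_{l'}}$. Thus
$$f=\bar f(y)\,\partial_y+\big(A_f(y)z+c_f(y)\big)\partial_z.$$
The fields $\bar f\partial_y$ form a solvable transitive algebra, so the induction hypothesis gives $y(t)$.

The map $f\mapsto\hat f=\bar f\partial_y+A_fz\,\partial_z$ is a homomorphism. Hence the matrices $A_f(0)$ with $\bar f(0)=0$ form a solvable Lie algebra. By Lie's theorem they preserve a complete flag $F_0$ in $\mathbb C^p$.

The fields $\hat f$ induce vector fields on the space of pairs $(y,F)$, where $F$ is a complete flag. At $(0,F_0)$ their values project isomorphically onto the $y$-space. The projection is onto by transitivity, and injective by the choice of $F_0$. A piece of the orbit of $(0,F_0)$ is therefore the graph of an invariant analytic family of flags $F(y)$.

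Choose an analytic frame $G(y)$ adapted to $F(y)$ and put $\zeta=G(y)^{-1}z$. Then $\zeta'=M(t)\zeta+c(t)$, where $M$ is upper triangular and the entries of $M$ and $c$ are analytic functions of $y(t)$ and $a(t)$. Variation of constants solves these equations one at a time, starting with the last. This proves the claim.

Finally, divide $[0,1]$ into finitely many intervals, on each of which the solution for $a^0$ stays in one such neighbourhood. The same division works for nearby $a$. Concatenate the local formulas. ∎

## 4 Shallow tensors

For the converse we need a measure of the complexity of derivatives. Fix finite sets $I_1,\dots,I_k$. For non-empty $S\subseteq[k]$, an *$S$-tensor* is a real function on $I_S=\prod_{j\in S}I_j$.

**Definition 4.** The class $\mathcal T(0,s)$ consists of all $S$-tensors with $|S|=1$. An $S$-tensor lies in $\mathcal T(\Delta+1,s)$ if it is a sum of at most $s$ products $T_1\cdots T_t$, where $t\ge1$, each $T_l\in\mathcal T(\Delta,s)$ is an $S_l$-tensor, and $S_1,\dots,S_t$ partition $S$. The partition may vary between summands.

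These are the coefficient tensors of set-multilinear formulas of bounded product depth. The classes increase with $\Delta$ and $s\ge1$, and are closed under scalar multiples. One-element index sets can be deleted without leaving the class, since a factor involving only such sets is a scalar.

Let $P,Q\ge2$ be integers with $P^2-2Q^2=1$. There are arbitrarily large such pairs. For an integer $q\ge2$, put $N=q^Q$. Consider two words of length $PQ$ over $[q]$. Cut the first into $Q$ *row blocks* of length $P$, and the second into $P$ *column blocks* of length $Q$.

Number these $d=P+Q$ blocks in order of their starting positions, breaking ties arbitrarily. Let $I_j$ be the set of possible contents of block $j$. The $[d]$-tensor $\mathrm{Eq}$ equals $1$ if the two words are equal and $0$ otherwise.

The next lemma and its proof are a variant of [14], which refines the rank method of [19]. The stability of that bound under approximation was observed in [2].

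**Lemma 2.** *Let $B\ge1$ and $(8B)^{2^\Delta}\le Q$. If $T\in\mathcal T(\Delta,s)$ and $|T-\mathrm{Eq}|\le\frac12N^{-P}$ entrywise, then $s^\Delta\ge N^B$.*

*Proof.* View an $S$-tensor $U$ as a matrix, with rows indexed by the contents of the row blocks in $S$ and columns by those of the column blocks. Put $\operatorname{rk}U=\operatorname{rank}(U)/\sqrt{|I_S|}$. This quantity is at most $1$, subadditive, and multiplicative on products with disjoint sets $S$.

Suppose $S$ has $i$ row blocks and $j$ column blocks, where $1\le i+j\le Q/2$. Since $2i^2\ne j^2$,
$$|(iP)^2-(jQ)^2|=|Q^2(2i^2-j^2)+i^2|\ge\tfrac34Q^2.$$
Also $iP+jQ\le\frac32Q|S|$, so $|iP-jQ|\ge Q/(2|S|)$. The rank is at most the smaller dimension of the matrix. Hence every such $S$-tensor satisfies
$$\operatorname{rk}U\le q^{-|iP-jQ|/2}\le N^{-1/(4|S|)}.\tag{4.1}$$

Put $d_0=2$ and $d_{l+1}=4Bd_l^2$. Then $d_l=(8B)^{2^l}/(4B)\le Q/2$ for $l\le\Delta$. We claim that, for $l\le\Delta$, every $S$-tensor $U\in\mathcal T(l,s)$ with $|S|\ge d_l$ has $\operatorname{rk}U\le s^lN^{-B}$.

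For $l=0$ the claim is vacuous. For $l+1$, consider one product in $U$. If some factor involves at least $d_l$ blocks, induction bounds $\operatorname{rk}$ of the product by $s^lN^{-B}$. Otherwise there are at least $4Bd_l$ factors. By (4.1) each has $\operatorname{rk}\le N^{-1/(4d_l)}$, so the product has $\operatorname{rk}\le N^{-B}$. Summing proves the claim.

The matrix of $\mathrm{Eq}$ is the identity of size $N^P$. The matrix of $T$ differs from it by at most $\frac12$ in operator norm, so it is invertible. Thus $1=\operatorname{rk}T\le s^\Delta N^{-B}$. ∎

**Lemma 3.** *There are $0/1$ matrices $A_j(\iota)$ of size $N^2\times N^2$, for $\iota\in I_j$, such that*
$$\mathrm{Eq}(\iota_1,\dots,\iota_d)=\big(A_1(\iota_1)\cdots A_d(\iota_d)\big)_{11}.$$

*Proof.* Read the blocks in order. At each stage a prefix of each word has been read, and the two lengths differ by at most $P$. Store the part of the longer prefix that has not yet been compared, and reject on a mismatch. Each stage has at most $q^P\le N^2$ states. Take the transition matrices, numbering the empty initial and final state by $1$ and padding with zeros. ∎

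Define $\beta_0(Z)=Z$ and
$$\beta_{r+1}(Z_1,\dots,Z_{2^{r+1}})=\big[\beta_r(Z_1,\dots,Z_{2^r}),\ \beta_r(Z_{2^r+1},\dots,Z_{2^{r+1}})\big].$$
A *pattern of height $r$* is an iterated commutator $W=\beta_r(Z_1,\dots,Z_{2^r})$ in non-commuting symbols $X_1,\dots,X_k$, each occurring exactly once. We number the symbols so that $X_j$ occurs in $Z_j$ for $j\le2^r$. The following construction adapts [3, 4].

**Lemma 4.** *Let $W$ be a pattern of height $r$, and let $A_1,\dots,A_{2^r}$ be $w\times w$ matrices of commuting indeterminates. There is a sequence of at most $C_Ww^r$ pairs $(j_\nu,c_\nu)$, with $C_W\in\mathbb N$ independent of $w$, such that*
$$\sum_{\substack{\nu_1<\dots<\nu_k\\ \{j_{\nu_1},\dots,j_{\nu_k}\}=[k]}}c_{\nu_1}\cdots c_{\nu_k}\,X_{j_{\nu_1}}\cdots X_{j_{\nu_k}}=(A_1\cdots A_{2^r})_{11}\,W.\tag{4.2}$$
*Here $c_\nu$ is plus or minus an entry of $A_{j_\nu}$ if $j_\nu\le2^r$, and is $\pm1$ otherwise.*

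*Proof.* Adjoin central elements $\epsilon_j$ with $\epsilon_j^2=0$, and write $\epsilon_S=\prod_{j\in S}\epsilon_j$. For non-empty $S$, call a multiple $u$ of $\epsilon_S$ *realised* if $1+u$ is a product of factors $1+\epsilon_jcX_j$ with permitted coefficients $c$.

If $u$ is realised, so is $-u$: reverse the product and change all signs. If $u,u'$ are realised multiples of $\epsilon_S$ and $v$ is a realised multiple of $\epsilon_{S'}$, then
$$(1+u)(1+u')=1+u+u',\qquad(1+u)(1+v)(1-u)(1-v)=1+[u,v].$$
So $u+u'$ and $[u,v]$ are realised.

Let $S_j$ index the symbols in $Z_j$. By the commutator identity, each $\epsilon_{S_j}(A_j)_{\alpha\gamma}Z_j$ is realised with a number of factors independent of $w$. An entry of a matrix product is a sum of $w$ products of entries of its two halves. Each of the $r$ levels of $\beta_r$ therefore multiplies the number of factors by at most $4w$. This realises $\epsilon_{[k]}(A_1\cdots A_{2^r})_{11}W$. Comparing coefficients of $\epsilon_{[k]}$ gives (4.2). ∎

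## 5 The solvability criterion

We first show that formulas have shallow derivatives. We then find the tensor $\mathrm{Eq}$ among the derivatives of a non-solvable endpoint map.

### 5.1 Derivatives of formulas

Consider a formula representing $E$ near $a^0$, evaluated at (3.1). Each of its functions $u$ is jointly analytic, respectively smooth, in its arguments and $\varepsilon$. For (S), (C) and (R) this follows from the chain rule and the implicit function theorem. For (L) it follows from continuity of $\Lambda$, which also shows that $\Lambda$ commutes with $\varepsilon$-derivatives. Indeed, $\varepsilon\mapsto v$ is analytic in some norm $|\cdot|_\rho$, respectively smooth in every norm $\|\cdot\|_p$.

For $S\subseteq[k]$ put
$$u^S=\Big(\prod_{j\in S}\partial_{\varepsilon_j}\Big)u\Big|_{\varepsilon=0}.$$
This depends only on the directions $b_j$ with $j\in S$. If each $b_j$ ranges over a finite list $(b_{j,\iota})_{\iota\in I_j}$, then $u^S(x)$ is an $S$-tensor for every point $x$ and non-empty $S$.

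We let these lists depend on an integer $\lambda\to\infty$. We assume that all their components satisfy, for a constant $C$,
$$|b(z)|\le\lambda^C\exp\big(2\lambda^2(\operatorname{Im}z)^2\big)\qquad(z\in\mathbb C).\tag{5.1}$$

Consider families of functions on a fixed box, indexed by $\lambda$ and by list indices. Bounds are always uniform in the list indices. For an integer $\mu\ge1$ we use the following terminology, borrowed from [7].

| | $\mu$-moderate | negligible |
|---|---|---|
| analytic | $\lvert u\rvert_\rho=O(e^{C\lambda^2})$ for some $\rho,C>0$ | $\lvert u\rvert_\rho=O(e^{-\gamma\lambda^3})$ for some $\rho,\gamma>0$ |
| smooth | $\lVert u\rVert_p=O(\lambda^{\mu p+C})$ for some $C$ and all $p$ | $\lVert u\rVert_p=O(\lambda^{-R})$ for all $p,R$ |

Three facts will be used.

- **(F1)** Sums, products, partial derivatives, multiplication by a fixed function and composition with a fixed inner map preserve $\mu$-moderate families, with the same $\mu$. They also preserve negligible families. A moderate family times a negligible one is negligible.
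- **(F2)** An admissible operator preserves negligible families and sends $\mu$-moderate families to $\theta\mu$-moderate ones. In the analytic case take $\theta=1$.
- **(F3)** Let $\Pi_M$ be polynomial interpolation on the product grid of $M$ Chebyshev nodes per variable. If $u$ is $\mu$-moderate and $M=\lambda^{\mu+2}$, then $u-\Pi_Mu$ is negligible.

Fact (F1) follows from the Leibniz and chain rules, and from Cauchy's estimates in the analytic case. Fact (F2) follows directly from Definition 2. Fact (F3) is verified in Appendix A.1.

**Lemma 5.** *For every formula representing $E$ near $a^0$ there are positive integers $\Delta,c$ with the following property. For every $k$, all lists satisfying (5.1), and every output $u$, there are tensors $T\in\mathcal T(\Delta,s)$ with $s=O(\lambda^c)$ such that*
$$u^{[k]}-T=O(\lambda^{-R})\quad\text{entrywise, for every }R.$$
*The implied constants may depend on $k$ and on the constant in (5.1), but $\Delta$ and $c$ do not.*

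*Proof.* We prove the following for every function $u$ of the formula, by induction along the list. There are $\mu,\Delta,c$, depending only on the formula, such that for each non-empty $S$:

- $u^S$ is $\mu$-moderate;
- $u^S$ differs negligibly from a family $\tilde u^S$ with $\tilde u^S(x)\in\mathcal T(\Delta,s)$ for all $x$, where $s=O(\lambda^c)$.

For (I), we have $u^S=0$ if $|S|\ge2$, and every tensor with $|S|=1$ has depth zero. By (5.1) and Cauchy's estimates the family is $1$-moderate. In the smooth case use circles of radius $1/\lambda$.

For every other rule, $u^S$ is a finite sum of terms
$$\psi\cdot\prod_{l=1}^tD_l\big(v_l^{S_l}\big).\tag{5.2}$$
Here $S_1,\dots,S_t$ are non-empty and partition $S$, and the $v_l$ are earlier functions. The function $\psi$, the linear operators $D_l$ and the number of terms are independent of $\lambda$ and of the directions. We check this rule by rule.

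For (L) there is the single term $\Lambda(v^S)$. For (S) and (C) apply the chain rule. Each $D_l$ then has the form $v\mapsto(\partial^\alpha v)\circ\varphi$, where the map $\varphi$ is determined by the formula at $a^0$. Factors with no $\varepsilon$-derivative go into $\psi$.

For (R), differentiate the defining equations in the $\varepsilon_j$, $j\in S$, and invert the Jacobian at $a^0$. This expresses $g^S$ through the $g^{S'}$ with $S'\subsetneq S$ and spatial derivatives of the $v_l^{S''}$ at $(x,g^\varnothing(x))$. In every product the non-empty index sets partition $S$. Induction on $|S|$ gives (5.2), with operators $D_l$ of the same form as for (C).

Let $\mu,\Delta,c$ work for all earlier functions. By (F1) and (F2), $u^S$ is $\theta\mu$-moderate for (L) and $\mu$-moderate for the other rules. Put $M=\lambda^{\mu+2}$. Define $\tilde u^S$ by replacing each factor $D_l(v_l^{S_l})$ in (5.2) with
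$$D_l\big(\Pi_M\tilde v_l^{S_l}\big)=\sum_{y}\tilde v_l^{S_l}(y)\,D_l(\ell_y).\tag{5.3}$$
Here $y$ runs over the grid, and $\ell_y$ is its Lagrange basis polynomial. By (F1)–(F3), this changes $u^S$ negligibly.

At a fixed point $x$, the expression (5.3) is a linear combination of at most $M^D$ tensors in $\mathcal T(\Delta,s)$, where $D$ is the largest dimension of a box in the formula. Taking products, and then a sum with a bounded number of terms, gives $\tilde u^S(x)\in\mathcal T(\Delta+2,s')$ with $s'=O(\lambda^c+\lambda^{(\mu+2)D})$. This completes the induction. ∎

### 5.2 Derivatives of the endpoint map

Let $\Psi_t$ be the flow of (1.1) for $a=a^0$, defined near $x_0$ for $t\in[0,1]$. Put $Y_i(t)=\Psi_t^*f_i$. For $a=a^0+b$, the substitution $x(t)=\Psi_t(z(t))$ gives
$$z'=Y_b(t)(z),\qquad z(0)=x_0,$$
where $Y_b(t)=\sum_ib^{(i)}(t)Y_i(t)$ and $b^{(i)}$ is the $i$-th component of $b$.

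Let $h$ be a component of $\Psi_1$, and let $E_h(a)=h(z(1))$ be the corresponding component of $E$. Iterating the identity
$$h(z(t))=h(x_0)+\int_0^t(Y_b(s)h)(z(s))\,ds$$
gives the Volterra expansion [1, Chapter 2]. Its remainder after order $k$ is $O(|\varepsilon|^{k+1})$ along (3.1). Therefore
$$E_h^{[k]}=\sum_{\pi}\ \int_{0<t_{\pi(1)}<\dots<t_{\pi(k)}<1}\big(Y_{b_{\pi(1)}}(t_{\pi(1)})\cdots Y_{b_{\pi(k)}}(t_{\pi(k)})h\big)(x_0)\,dt,\tag{5.4}$$
where $\pi$ runs over the permutations of $[k]$.

**Lemma 6.** *Suppose (1.1) is not solvable at $x_0$. For every $r$ there are a pattern $W$ of height $r$ in $k$ symbols, indices $i_j\in[m]$, orders $\sigma_j\ge0$ and a component $h$ of $\Psi_1$ such that*
$$(Wh)(x_0)\ne0\qquad\text{for}\quad X_j=\partial_t^{\sigma_j}Y_{i_j}(\tfrac12).$$

*Proof.* Let $\mathfrak h_\sigma$ be the Lie algebra generated by the fields $\mathrm{ad}_{f_0}^{\,l}f_i$ with $i\ge1$ and $l\le\sigma$. Put $\mathfrak h_{-1}=0$ and $\mathfrak h=\bigcup_\sigma\mathfrak h_\sigma$. Since $[f_0,\mathfrak h_\sigma]\subseteq\mathfrak h_{\sigma+1}$, the algebra $\mathfrak h$ is an ideal and $\mathfrak g=\mathbb Rf_0+\mathfrak h$. Hence $\mathfrak g^{(r+1)}\subseteq\mathfrak h^{(r)}$. By Lemma 1, $\mathfrak h^{(r)}$ does not vanish at $\Psi_{1/2}(x_0)$.

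We have $\partial_t^\sigma Y_i(t)=\Psi_t^*(\nabla^\sigma f_i)$, where
$$\nabla=\partial_t+\mathrm{ad}_{f_0}+\sum_la_l^0(t)\,\mathrm{ad}_{f_l}.$$
By induction on $\sigma$, the difference $\nabla^\sigma f_i-\mathrm{ad}_{f_0}^{\,\sigma}f_i$ is a finite combination of elements of $\mathfrak h_{\sigma-1}$ with coefficients analytic in $t$. A second induction shows that the fields $\nabla^lf_i$ at $t=\frac12$, with $l\le\sigma$, generate $\mathfrak h_\sigma$.

Thus $\mathfrak h^{(r)}$ is spanned by patterns of height $r$ evaluated at such fields. One of these values is non-zero at $\Psi_{1/2}(x_0)$. Its pull-back $W$ is non-zero at $x_0$. Since $\Psi_1$ is a local diffeomorphism, $(Wh)(x_0)\ne0$ for some component $h$. ∎

Next we produce the fields $X_j$ by short pulses. Fix an integer $R\ge1$. Choose $\kappa(t)$, a real polynomial times $e^{-t^2}$, with $\int_{\mathbb R}\kappa=1$ and $\int_{\mathbb R}t^l\kappa=0$ for $1\le l<R$. This is possible because the Gram matrix of the monomials is invertible.

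For an integer $L\ge4$ and $\nu\in[L]$, put $\lambda=L^3$, $\tau_\nu=\frac12+\nu L^{-2}$ and
$$\psi_{\nu,\sigma}(t)=\sum_{l<R}\frac{(\frac12-\tau_\nu)^l}{l!}\Big(-\frac d{dt}\Big)^{\sigma+l}\Big[\lambda\,\kappa\big(\lambda(t-\tau_\nu)\big)\Big].$$
Every derivative of $\kappa$ is $O(e^{2(\operatorname{Im}z)^2})$ on $\mathbb C$. So for bounded $\sigma$, any sum of at most $L$ pulses with coefficients in $\{0,\pm1\}$ satisfies (5.1). Write $e_1,\dots,e_m$ for the unit vectors of $\mathbb R^m$.

**Lemma 7.** *With the data of Lemma 6, let $\nu_1,\dots,\nu_k\in[L]$ be distinct and let $b_j=\psi_{\nu_j,\sigma_j}e_{i_j}$. Let $\pi$ be the permutation with $\nu_{\pi(1)}<\dots<\nu_{\pi(k)}$. Then, uniformly in the $\nu_j$,*
$$E_h^{[k]}=\big(X_{\pi(1)}\cdots X_{\pi(k)}h\big)(x_0)+O(L^{-R}).$$

*Proof.* For real $t$ with $|t-\tau_\nu|\ge\frac12L^{-2}$ we have $\lambda|t-\tau_\nu|\ge L/2$. There the pulse is smaller than every inverse power of $L$. Up to errors of that size, only $\pi$ contributes to (5.4), and its domain of integration may be replaced by $[0,1]^k$. What remains is
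$$\int_{[0,1]^k}H(t)\prod_j\psi_{\nu_j,\sigma_j}(t_j)\,dt,\qquad H(t)=\big(Y_{i_{\pi(1)}}(t_{\pi(1)})\cdots Y_{i_{\pi(k)}}(t_{\pi(k)})h\big)(x_0).$$
The function $H$ is smooth and belongs to a finite set independent of $L$.

Integrate by parts. The boundary terms are again smaller than every inverse power of $L$. By the moment conditions on $\kappa$, the result is
$$\sum_{l\in\{0,\dots,R-1\}^k}\ \prod_j\frac{(\frac12-\tau_{\nu_j})^{l_j}}{l_j!}\ \partial^{\sigma+l}H(\tau_{\nu_1},\dots,\tau_{\nu_k})+O(\lambda^{-R}),$$
where $\sigma=(\sigma_1,\dots,\sigma_k)$. Since $|\tau_\nu-\frac12|\le1/L$, Taylor's theorem gives $\partial^\sigma H(\frac12,\dots,\frac12)+O(L^{-R})$. This is the stated value. ∎

We can now prove the main result.

**Theorem 2.** *For every analytic system (1.1) and every $a^0\in\mathcal U$, the following are equivalent.*

1. *An analytic formula represents $E$ near $a^0$.*
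2. *A smooth formula represents $E$ near $a^0$.*
3. *A classical formula represents $E$ near $a^0$.*
4. *The system is solvable at $x_0$.*

*Proof.* Theorem 1 shows that (4) implies (3), and (3) implies (1) and (2). Suppose that (1) or (2) holds and (4) fails. Choose parameters in the following order.

- Take $\Delta,c$ from Lemma 5.
- Take a solution of $P^2-2Q^2=1$, and put $d=P+Q$, $r=\lceil\log_2d\rceil$ and $B=6rc\Delta+1$. Since $B=O(\log Q)$, we can choose $Q$ so large that $(8B)^{2^\Delta}\le Q$.
- Take $W,k,i_j,\sigma_j,h$ from Lemma 6 for this $r$. Put $\eta=(Wh)(x_0)\ne0$ and $R=k+P+1$.

Now let $q\to\infty$, with $N=q^Q$, $L=C_WN^{2r}$ and $\lambda=L^3$.

For $j\le d$, take $I_j$ and $A_j(\iota)$ from Lemma 3. For $d<j\le k$, let $I_j$ have one element, and let $A_j$ be the identity matrix if $j\le2^r$. Apply Lemma 4 with $w=N^2$. For $\iota\in I_{j_\nu}$, let $c_\nu(\iota)\in\{0,\pm1\}$ be the resulting value of $c_\nu$. Define
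$$b_{j,\iota}=\sum_{\nu:\,j_\nu=j}c_\nu(\iota)\,\psi_{\nu,\sigma_j}\,e_{i_j}.$$
These directions satisfy (5.1).

Expand (5.4) multilinearly. There are at most $L^k$ terms, and each involves $k$ distinct indices $\nu$. Lemma 7, identity (4.2) and Lemma 3 give
$$E_h^{[k]}=\eta\,\mathrm{Eq}+O(L^{k-R})=\eta\,\mathrm{Eq}+o(N^{-P}).$$
Apply Lemma 5, divide by $\eta$ and delete the one-element index sets. We obtain $T\in\mathcal T(\Delta,s)$ with
$$T-\mathrm{Eq}=o(N^{-P}),\qquad s=O(\lambda^c)=O(N^{6rc}).$$
For large $q$, Lemma 2 yields $N^B\le s^\Delta=O(N^{B-1})$, a contradiction. ∎

**Corollary 1.** *The following hold for analytic and smooth formulas, near every $a^0\in\mathcal U$.*

1. *No formula gives $x(1)$ for the Riccati equation $x'=a(t)-x^2$.*
2. *No formula gives $(y(1),y'(1))$ for $y''=a(t)y$ with fixed non-zero initial data. Hence none gives the function $y$ on $[0,1]$.*
3. *For constant matrices $M_i$, the fundamental matrix at time $1$ of $y'=(M_0+\sum_ia_i(t)M_i)y$ has a formula if and only if $M_0,\dots,M_m$ generate a solvable Lie algebra.*
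4. *For $V$ analytic on an open interval, the endpoint map of $x''=V(x)+a(t)$ has a formula if and only if $V$ is affine.*

Item 3 covers the attitude of a rigid body with prescribed angular velocity and the driven two-level quantum system. Item 4 covers the forced pendulum. The Lie algebra computations are in Appendix A.2.

## 6 Constraints with integrals

Constraints can define a number without giving a formula for it. They may use auxiliary variables, inequalities, case distinctions and degenerate equations. The constraints might also be chosen separately for each coefficient $a$. We show that these possibilities do not help for generic $a$.

Let $\mathcal F$ be a countable set of analytic functions on open subsets of Euclidean spaces, containing addition, multiplication and the rational constants. *Terms* are built from variables by

- applying functions in $\mathcal F$;
- applying $\operatorname{Re}a_i$ and $\operatorname{Im}a_i$, viewed as functions of two real variables;
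- differentiating with respect to a variable;
- integrating a variable over $[0,1]$.

An integral is defined where its integrand is defined on the whole interval. By induction, each term is defined on an open set of pairs $(a,\xi)$. There it is analytic in $\xi$, and it and its $\xi$-derivatives are continuous in $(a,\xi)$. If it is defined on a box for $a=a^0$, then one analytic formula produces it on that box for all $a$ near $a^0$.

**Definition 5.** An *instance* is a Boolean combination of atoms $t>0$ and $t=0$, where the $t$ are terms. A *solution* for $a$ is a point at which all these terms are defined and the instance is true. The instance *determines* a vector in $\mathbb R^n$ for $a$ if it has a solution, and the first $n$ coordinates of every solution form that vector.

This includes the bounded instances of [5] over $\mathcal F$, since bounds on variables are expressed by atoms. The next lemma is a standard reduction to regular zeros; compare [24].

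**Lemma 8.** *If an instance in $\ell$ variables has a solution for $a$, then one of its solutions is a common zero of $\ell$ terms with invertible Jacobian.*

*Proof.* Let $\xi^*$ be a solution. Among terms in these variables that vanish at $\xi^*$, choose $t_1,\dots,t_p$ with independent gradients there and $p$ maximal. Choose a set $J$ of $p$ variables in which their Jacobian is invertible. Near $\xi^*$, their zero set $Z$ is an analytic manifold parametrised by the other variables.

For $j\notin J$ and a term $t$, let $D_jt$ be the Jacobian determinant of $(t_1,\dots,t_p,t)$ in the variables $(\xi_J,\xi_j)$. This is a term. On $Z$, the operator $D_j$ is a non-vanishing multiple of differentiation in the parameter $\xi_j$.

If $t$ vanishes at $\xi^*$, then so does $D_jt$, by maximality of $p$. Iterating shows that $t|_Z$ vanishes to infinite order at $\xi^*$, hence on a neighbourhood. All atoms therefore keep their truth values on $Z$ near $\xi^*$. Add equations that fix the variables outside $J$ at nearby rationals. ∎

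**Theorem 3.** *Suppose (1.1) is not solvable at $x_0$. For all $a\in\mathcal U$ outside a meagre set, no instance over $\mathcal F$ determines $E(a)$.*

*Proof.* If an instance determines $E(a)$, then by Lemma 8 the vector $E(a)$ consists of the first $n$ coordinates of a regular zero of a square system of terms. There are countably many such systems. Fix one.

By the implicit function theorem and second countability, the pairs $(a,\xi)$ with $a\in\mathcal U$ and $\xi$ a regular zero are covered by countably many graphs of continuous maps $g:\mathcal V\to\mathbb R^\ell$. Here $\mathcal V\subseteq\mathcal U$ is open and each $g(a)$ is a regular zero. By rule (R), an analytic formula gives $g$ near each point of $\mathcal V$.

The set of $a\in\mathcal V$ for which the first $n$ coordinates of $g(a)$ equal $E(a)$ is closed in $\mathcal V$. By Theorem 2 it has no interior point. The exceptional coefficients thus lie in a countable union of nowhere dense sets. ∎

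Since $\mathcal U$ is a Baire space, the non-exceptional coefficients are dense.

## 7 Conclusion

For ODEs of the form (1.1) with arbitrary coefficients, definite integrals and admissible linear operators solve nothing that classical quadratures cannot solve. The boundary is solvability of the Lie algebra at the initial point. Implicit definitions by ODEs are therefore a proper extension of constraint languages with integrals, already for one Riccati equation with an entire coefficient.

The results concern formulas valid for all nearby coefficients, and constraints for generic coefficients. They do not decide whether a particular equation, such as Mathieu's, has an integral representation with prescribed kernels. Remark 1 shows that the answer depends on the regularity allowed, as it does for superpositions in Hilbert's thirteenth problem [22].

## References

1. Agrachev, A.A., Sachkov, Yu.L.: *Control Theory from the Geometric Viewpoint*. Springer (2004)
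2. Andrews, R., Forbes, M.A.: Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. arXiv:2112.00792
3. Barrington, D.A.: Bounded-width polynomial-size branching programs recognize exactly those languages in NC¹. J. Comput. Syst. Sci. 38 (1989)
4. Ben-Or, M., Cleve, R.: Computing algebraic formulas using a constant number of registers. SIAM J. Comput. 21 (1992)
5. Brauße, F., Korovin, K., Korovina, M.V., Müller, N.Th.: The ksmt calculus is a δ-complete decision procedure for non-linear constraints. CADE (2021). arXiv:2104.13269
6. Cariñena, J.F., Falceto, F., Grabowski, J.: Solvability of a Lie algebra of vector fields implies their integrability by quadratures. J. Phys. A 49 (2016)
7. Colombeau, J.F.: *New Generalized Functions and Multiplication of Distributions*. North-Holland (1984)
8. Friedman, H.: The computational complexity of maximization and integration. Adv. Math. 53 (1984)
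9. Gao, S., Avigad, J., Clarke, E.M.: δ-complete decision procedures for satisfiability over the reals. IJCAR (2012)
10. Gao, S., Kong, S., Clarke, E.M.: Satisfiability modulo ODEs. FMCAD (2013)
11. Kac, M.: A stochastic model related to the telegrapher's equation. Rocky Mountain J. Math. 4 (1974)
12. Kawamura, A.: Lipschitz continuous ordinary differential equations are polynomial-space complete. Comput. Complexity 19 (2010)
13. Khovanskii, A.: *Topological Galois Theory*. Springer (2014)
14. Limaye, N., Srinivasan, S., Tavenas, S.: Superpolynomial lower bounds against low-depth algebraic circuits. FOCS (2021)
15. Liouville, J.: Remarques nouvelles sur l'équation de Riccati. J. Math. Pures Appl. 6 (1841)
16. Merrill, W., Petty, J., Sabharwal, A.: The illusion of state in state-space models. ICML (2024)
17. Müller, N.Th.: Uniform computational complexity of Taylor series. ICALP (1987)
18. Müller, N.Th., Moiske, B.: Solving initial value problems in polynomial time. Proc. 22 JAIIO (1993)
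19. Nisan, N., Wigderson, A.: Lower bounds on arithmetic circuits via partial derivatives. Comput. Complexity 6 (1997)
20. Rivlin, T.J.: *Chebyshev Polynomials*, 2nd edn. Wiley (1990)
21. Rivera, C., Bhusal, B., Chadha, R., Sistla, A.P., Viswanathan, M.: Checking δ-satisfiability of reals with integrals. OOPSLA (2025)
22. Vitushkin, A.G.: On Hilbert's thirteenth problem and related questions. Russian Math. Surveys 59 (2004)
23. Wei, J., Norman, E.: On global representations of the solutions of linear differential equations as a product of exponentials. Proc. Amer. Math. Soc. 15 (1964)
24. Wilkie, A.J.: Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. J. Amer. Math. Soc. 9 (1996)

## A Proofs

### A.1 Proof of (F3)

We use standard properties of Chebyshev polynomials [20]. Rescale the box to $[-1,1]^D$ and expand $u=\sum_\alpha u_\alpha T_\alpha$ in products of Chebyshev polynomials. The nodes in each variable are the zeros of $T_M$.

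Interpolation fixes $T_\alpha$ if all $\alpha_i<M$. Otherwise it sends $T_\alpha$ to zero or to $\pm T_{\alpha'}$ with $\alpha'\le\alpha$ componentwise. Thus
$$u-\Pi_Mu=\sum_{\max_i\alpha_i\ge M}u_\alpha\,(T_\alpha-\Pi_MT_\alpha).$$
Up to bounded factors, the $u_\alpha$ are Fourier coefficients of $u(\cos\vartheta_1,\dots,\cos\vartheta_D)$.

In the smooth case, integration by parts gives $|u_\alpha|\le C_l\|u\|_l(1+|\alpha|)^{-l}$ for every $l$. Markov's inequality gives $\|T_\alpha\|_p\le(1+|\alpha|)^{2p}$. Hence, for $l>2p+D$,
$$\|u-\Pi_Mu\|_p=O\big(M^{2p+D-l}\lambda^{\mu l+C}\big)=O\big(\lambda^{(\mu+2)(2p+D)+C-2l}\big).$$
Since $l$ is arbitrary, the family is negligible.

In the analytic case, let $|u|_\rho=O(e^{C\lambda^2})$. The Taylor series extend $u$ to a fixed complex neighbourhood of the box, with bound $O(|u|_\rho)$. Shifting contours gives $|u_\alpha|=O(|u|_\rho\,e^{-3\gamma|\alpha|})$ for some $\gamma>0$ independent of $\lambda$.

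On a small enough complex neighbourhood, $|T_\alpha|\le e^{\gamma|\alpha|}$ for all $\alpha$. Cauchy's estimates then give $|T_\alpha|_{\rho'}\le e^{\gamma|\alpha|}$ for some $\rho'>0$. Therefore
$$|u-\Pi_Mu|_{\rho'}=O(e^{C\lambda^2-\gamma M}),$$
which is negligible because $M\ge\lambda^3$. ∎

### A.2 Proof of Corollary 1

In each case we apply Theorem 2.

1. The algebra is spanned by $\partial_x$, $x\partial_x$ and $x^2\partial_x$. It equals its derived algebra and contains the nowhere vanishing field $\partial_x$.

2. The algebra is $\mathfrak{sl}_2(\mathbb R)$ acting linearly on $(y,y')$. It equals its derived algebra and vanishes only at the origin. A formula for the function $y$ would give $y(1)$ and $y'(1)$ by rule (L).

3. Take the fundamental matrix $G$ as the state. The fields $G\mapsto MG$ are determined by their values at the identity, and their brackets correspond to matrix commutators up to sign. Solvability at the identity is thus solvability of the matrix algebra.

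4. Here $f_0=v\partial_x+V(x)\partial_v$ and $f_1=\partial_v$. We have $[\partial_v,f_0]=\partial_x$ and $U:=[\partial_x,f_0]=V'(x)\partial_v$. If $V$ is affine, then $\mathfrak g^{(1)}$ consists of constant fields, so $\mathfrak g^{(2)}=0$.

   Conversely, suppose the system is solvable at its initial point. There is only one orbit, so $\mathfrak g$ is solvable by Lemma 1. Since $\mathfrak g$ contains all constant fields, the Jacobian matrices of its fields at any given point are also those of its fields vanishing there. They therefore form a solvable Lie algebra and have a common complex eigenvector.

   Suppose $V''(x)\ne0$ at that point. The only eigendirection of the Jacobian of $U$ is $\partial_v$. But $[[U,f_0],f_0]$ has $x$-component $-2vV''(x)$, so its Jacobian does not preserve that direction. Hence $V''=0$ everywhere. ∎
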